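\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\title[Onsager's conjecture for fractional KdV and DP equations]{Onsager's conjecture for fractional Korteweg--De Vries and Degasperis--Procesi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Onsager threshold for fractional Korteweg--De Vries and Degasperis--Procesi equations whose dispersion is given by a Fourier multiplier of order $-s\in(-1/3,0)$. Every continuous solution is $s$-H\"older in space, like the highest traveling wave, and a periodic one conserves energy if it lies in $L^3_tC^\beta_x$ for some $\beta>1/3$. We construct continuous solutions that lie in this space for every $\beta<1/3$ and do not conserve energy. They start from any smooth periodic datum (positive, for the second equation). They are smooth outside a set of times of dimension $2s/(1-s)$, which is the least possible.
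\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the fractional Korteweg--De Vries (fKdV) equation
\begin{equation}\label{eq:fkdv}
u_t+uu_x+(\Lambda^{-s}u)_x=0
\end{equation}
and the fractional Degasperis--Procesi (fDP) equation
\begin{equation}\label{eq:fdp}
u_t+uu_x+\tfrac32(\Lambda^{-s}u^2)_x=0.
\end{equation}
Here $s\in(0,1)$, and $\Lambda^{-s}$ is the Fourier multiplier with symbol $(1+\xi^2)^{-s/2}$. {\O}rke \cite{orke} showed that both equations have highest traveling waves, with cusps of exact H\"older regularity $s$. We ask how rough an unsteady wave can be, and how much roughness it takes to break the conservation of energy.

A \emph{continuous solution} is a bounded, continuous, real function that satisfies the equation in distributions. If it has period $P$ in $x$, its energy is
\[
\En(t)=\frac12\int_0^P u\,Bu\,dx,\qquad B=\begin{cases}\id&\text{for \eqref{eq:fkdv}},\\ (1+3\Lambda^{-s})^{-1}&\text{for \eqref{eq:fdp}}.\end{cases}
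\]
Smooth solutions conserve $\En$. The set of \emph{singular times} $\Sigma(u)$ is the smallest closed set of times outside which $u$ is smooth.

\subsection{Main results}

We write $\dim$ for Hausdorff dimension and put
\[
\beta_p=s+\frac{1-3s}{p},\qquad\text{so that}\qquad \beta_3=\frac13.
\]

\begin{theorem}\label{thm:fkdv}
Let $s\in(0,1/3)$ and $P\in(0,\infty)$, and consider $P$-periodic solutions of the fKdV equation.
\begin{itemize}
\item[(i)] Every continuous solution $u$ on an open time interval is $s$-H\"older in space, locally uniformly in time. Its energy is constant if $u\in L^p_tC^\beta_x$ for some $p\in[1,3]$ and $\beta>\beta_p$, or if $\dim\Sigma(u)<2s/(1-s)$.
\item[(ii)] There is an integer $m$ such that, for every smooth solution $U$ on $[-T,0]$, the following holds with some $\delta>0$. Let $V$ be a smooth solution on $[0,T']$ with the same mean as $U$ and with $\norm{V(0)-U(0)}_{H^m}\le\delta$. Then there is a continuous solution $u$ on $[-T,T']$ which equals $U$ for $t\le-T/2$, equals $V$ for $t\ge0$, and satisfies
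\[
u\in L^\infty_tC^s_x\cap L^p_tC^\beta_x\qquad\text{for all }p\in[1,\infty)\text{ and }0<\beta<\beta_p.
\]
Moreover $\dim\Sigma(u)\le 2s/(1-s)$, with equality if $U$ and $V$ have different energies.
\end{itemize}
\end{theorem}

One can always choose $V$ with an energy different from that of $U$. Thus $\beta_p$ is the sharp threshold for energy conservation for every $p\in[1,3]$. In particular, Onsager's exponent $1/3$ is sharp in $L^3_tC^\beta_x$, for a scalar equation in one space dimension. Uniqueness fails below the threshold for every smooth datum. There are also nonzero solutions with compact support in time: take $U=0$ and $V(T')$ small and even, and reflect by $(t,x)\mapsto(2T'-t,-x)$. None of this can happen for $s>1/3$, where all continuous periodic solutions conserve energy (Proposition~\ref{prop:energy}).

The same thresholds hold when the nonlocal operator acts on $u^2$.

\begin{theorem}\label{thm:fdp}
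Theorem~\ref{thm:fkdv} holds for the fDP equation, provided that $U$ is strictly positive in part \textup{(ii)}.
\end{theorem}

The exponents come from the scaling of the highest wave, as the following informal count explains. A highest wave of wave number $\lambda$ has height about $\lambda^{-s}$ and time scale $\lambda^{s-1}$. A train of shorter waves, of wave number $\Gamma\lambda$ and comparable steepness, exerts a mean stress of size $(\Gamma\lambda)^{-2s}$. In time $\lambda^{s-1}$ this stress can change the primitive of $u$ by $\Gamma^{-2s}\lambda^{-1-s}$. The primitive of the train itself has size $(\Gamma\lambda)^{-1-s}$. The train can therefore be created and removed by about $\Gamma^{2s}$ changes of the same kind at the scale $\Gamma\lambda$. There is time for $\Gamma^{1-s}$ such changes, so the process closes when $2s<1-s$. The singular times then form a Cantor set of dimension $2s/(1-s)$.

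\begin{remark}
We do not decide the case $s=1/3$, the threshold for $p>3$ (in particular $p=\infty$), or the borderline $\beta=\beta_p$. Our solutions are not claimed to satisfy an entropy inequality.
\end{remark}

\subsection{Background}

Highest cusped waves were first constructed for the Whitham equation by Ehrnstr\"om and Wahl\'en \cite{ew}. Other orders of dispersion are treated in \cite{orke,hx,dahne}, and the precise form of the cusp in \cite{emv,lien}. All these works concern steady waves. The singularities usually studied in the unsteady problem are those of wave breaking \cite{hur,op}. For Burgers' equation with a bounded source, continuous solutions are rigid: they conserve entropy \cite{dafermos} and are H\"older continuous \cite{cmp}. One-sided H\"older bounds for entropy solutions with a nonlocal source of negative order are proved in \cite{mx}. The source $(\Lambda^{-s}u)_x$ in \eqref{eq:fkdv} has positive order $1-s$, and is not covered by these results.

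Onsager \cite{onsager} conjectured that $1/3$ is the H\"older threshold for energy conservation in the Euler equations. Conservation in $L^3_tC^\beta_x$ for $\beta>1/3$ follows from the work of Constantin, E and Titi \cite{cet}. The convex integration method of De Lellis and Sz\'ekelyhidi \cite{dls} led to counterexamples in $L^1_tC^\beta_x$ for all $\beta<1/3$ \cite{bdls}, and then to Isett's proof of the conjecture \cite{isett}. De Rosa and Haffter \cite{dh} showed that a non-conservative $C^\beta$ Euler flow has singular times of dimension at least $2\beta/(1-\beta)$, and conjectured that this is sharp. Our solutions attain the analogous bound with $\beta=s$. For one-dimensional dispersive equations, non-unique solutions have been constructed in \cite{christ,pathak,gmpr}. For a quadratic nonlinearity these lie below $L^2$, where the energy is not defined. We know of no earlier sharp Onsager theorem for such an equation.

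Several ideas below are borrowed. The gluing of exact solutions comes from \cite{isett}, and the concentration of errors in time from \cite{bcv,cl}. The wave trains are those of Whitham's modulation theory \cite{whitham}, and their mean effect is the radiation stress of \cite{lhs}. Our contribution is a scheme in which such trains, with heights that scale almost like that of the highest wave, serve as building blocks.

\subsection{Outline}

Section~\ref{sec:prelim} collects facts about $\Lambda^{-s}$ and about smooth solutions. Section~\ref{sec:fkdv} treats the fKdV equation. It begins with regularity and conservation, then builds the wave trains (Proposition~\ref{prop:train}, the main step), and ends with the iteration. Section~\ref{sec:fdp} gives the changes needed for the fDP equation.

\section{Preliminaries}\label{sec:prelim}

\subsection{The operator $\Lambda^{-s}$}

By \cite[Lemma 2.1]{orke}, $\Lambda^{-s}$ is convolution with
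\[
K_s(x)=c_s\int_0^\infty e^{-t-x^2/4t}\,t^{(s-3)/2}\,dt,
\]
which is even, decreasing in $|x|$, and has integral one. Since $|\partial_x^je^{-x^2/4t}|\lesssim t^{-j/2}e^{-x^2/8t}$ and $t+x^2/16t\ge|x|/2$, we have
\begin{equation}\label{eq:kernel}
|K_s^{(j)}(x)|\lesssim_j|x|^{s-1-j}e^{-|x|/2},\qquad \norm{K_s(\cdot+\ell)-K_s}_{L^1}=2\int_{-\ell/2}^{\ell/2}K_s\,dx\lesssim\ell^s.
\end{equation}

For $\kappa\in(0,1]$, let $\Lambda_\kappa$ be convolution with $\kappa K_s(\kappa\,\cdot)$. Put $\D=\kappa^{-s}\partial_x\Lambda_\kappa$, which has symbol $i\xi(\kappa^2+\xi^2)^{-s/2}$. With $\kappa=1/\lambda$, the substitution
\begin{equation}\label{eq:scaling}
u(t,x)=\lambda^{-s}\tilde u(\lambda^{1-s}t,\lambda x)
\end{equation}
turns \eqref{eq:fkdv} into
\begin{equation}\label{eq:rescaled}
\tilde u_t+\tilde u\tilde u_x+\D\tilde u=0.
\end{equation}
Integration by parts gives, with $H(z)=\kappa^{2-s}K_s'(\kappa z)$,
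\begin{equation}\label{eq:D}
\D f(x)=\int_\R H(z)\big(f(x-z)-f(x)\big)\,dz,\qquad |H^{(j)}(z)|\lesssim_j|z|^{s-2-j}.
\end{equation}
Hence $\norm{\D f}_\infty\lesssim\norm{f}_{C^1}$, uniformly in $\kappa$.

The next expansion is classical \cite[Chapter VIII]{taylor}. We include the proof because we need it uniformly in $\kappa$.

\begin{lemma}\label{lem:expansion}
Let $n,N\in\N$ and $h,\kappa\in(0,1]$. Let $b$ and $\phi$ be smooth, with $k=\phi'$ taking values in $[1/2,2]$. Put $E=e^{i\phi/h}$ and $\omega(\xi)=\xi(\kappa^2h^2+\xi^2)^{-s/2}$. Then
\begin{align*}
\D(bE^n)&=ih^{s-1}E^n\big(\omega(nk)b+h\mathcal R_nb\big)+O(h^N),\\
\Lambda_\kappa(bE^n)&=(\kappa h)^sE^n\,\mathcal R_n'b+O(h^N).
\end{align*}
Here $\mathcal R_n$ and $\mathcal R_n'$ are linear differential operators whose coefficients are smooth functions of $k$ and finitely many of its derivatives, uniformly in $h$ and $\kappa$. The errors are measured in $L^\infty(\R)$. Their constants depend only on $s,n,N$ and bounds for finitely many derivatives of $b$ and $k$.
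\end{lemma}

\begin{proof}
Let $a\in C_c^\infty(\R)$ have inverse Fourier transform $\check a$. Then
\[
a(-ih\partial_x)(bE^n)(x)=E^n(x)\int\check a(z)e^{-ink(x)z}\,\tilde b(h,z)\,dz,
\]
where
\[
\tilde b(h,z)=b(x-hz)\exp\Big(inhz^2\int_0^1(1-\tau)k'(x-\tau hz)\,d\tau\Big).
\]
Expand $\tilde b$ in powers of $h$ by Taylor's formula. The remainder grows polynomially in $z$, so it is integrable against $\check a$. The zeroth coefficient is $b(x)$, and the others are polynomials in $z$ that vanish at $z=0$. Each monomial $z^l$ contributes $i^la^{(l)}(nk)$.

Choose $\vartheta\in C_c^\infty(0,\infty)$ equal to one on $[1/4,4n]$. Apply the expansion with $a=\vartheta$ to $bE^n$ and to its derivative. This shows that $(1-\vartheta(-ih\partial_x))(bE^n)=O(h^N)$ in $C^1$, so $\D$ and $\Lambda_\kappa$ map this part to $O(h^N)$. For the remaining part take $a=\vartheta\omega$ and $a=\vartheta\omega/\xi$, respectively. These symbols are bounded in $C_c^\infty$ uniformly in $\kappa h$.
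\end{proof}

\subsection{Smooth solutions}

Both equations can be written as
\begin{equation}\label{eq:common}
Bu_t+uu_x+Su=0,
\end{equation}
with $S=\partial_x\Lambda^{-s}$ for \eqref{eq:fkdv} and $S=0$ for \eqref{eq:fdp}. The symbol of $B$ lies in $[1/4,1]$, and $S$ is skew-adjoint. The classical energy method for Burgers' equation therefore applies. A smooth periodic datum has a unique smooth solution, which conserves its mean and exists as long as $\norm{u_x}_\infty$ stays bounded. For $j\ge1$ it satisfies
\begin{equation}\label{eq:sobolev}
\norm{\partial_x^ju(t)}_{L^2}\le2\norm{\partial_x^ju(t_0)}_{L^2}\exp\Big(C_j\int_{t_0}^t\norm{u_x}_\infty\,dt'\Big).
\end{equation}

\section{The fKdV equation}\label{sec:fkdv}

\subsection{Regularity and conservation of energy}

We first show that no continuous solution is rougher than the highest wave. For steady, even waves that are monotone on a half period, this is the upper bound in \cite{orke}. Write $\osc_\ell f=\sup_{|x-y|\le\ell}|f(x)-f(y)|$.

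\begin{theorem}\label{thm:regularity}
Let $s\in(0,1)$, and let $u$ be a continuous solution of \eqref{eq:fkdv} on $I\times\R$, where $I$ is an open interval. Let $d(t)\in(0,\infty]$ be the distance from $t$ to $\partial I$. Then
\[
\osc_\ell u(t)\le C\big(\ell^s+\ell/d(t)\big)\qquad\text{for all }\ell>0,\ t\in I,
\]
where $C$ depends only on $s$.
\end{theorem}

\begin{proof}
We adapt the semiconcavity argument for Hamilton--Jacobi equations \cite{cs}. Put $Y=\Lambda^{-s}u$. There is a $C^1$ function $\Psi$ with $\Psi_x=u$ and $\Psi_t=-u^2/2-Y$. Along any $C^1$ curve $\gamma$,
\begin{equation}\label{eq:action}
\frac{d}{dt}\Psi(t,\gamma)=\tfrac12\dot\gamma^2-Y-\tfrac12(\dot\gamma-u)^2\le\tfrac12\dot\gamma^2-Y.
\end{equation}
Equality holds on characteristics, which exist by Peano's theorem. Write $\Delta_\ell^2f=f(\cdot+\ell)-2f+f(\cdot-\ell)$. Placing one difference on $K_s$ and one on $u$, we get from \eqref{eq:kernel} that
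\begin{equation}\label{eq:Y}
\norm{\Delta_\ell^2Y(t)}_\infty\lesssim\ell^s\osc_\ell u(t).
\end{equation}

Let $\gamma$ be a characteristic through $(t,x)$, and let $\tau\le d(t)/2$ be finite. Apply \eqref{eq:action} to $\gamma$ and to the two curves $\gamma(t')\pm\ell(1-|t'-t|/\tau)$. Integration over $[t-\tau,t]$ bounds $\Delta^2_\ell\Psi(t,x)$ from above, and integration over $[t,t+\tau]$ bounds it from below. The result is
\[
\norm{\Delta_\ell^2\Psi(t)}_\infty\le\ell^2/\tau+C\tau\ell^s\sup_{|t'-t|\le\tau}\osc_\ell u(t').
\]

Put $\ell_j=2^{-j}\ell$. Telescoping the difference quotients of $\Psi$ at $x$ and at $x+\ell$ gives
\[
|u(t,x+\ell)-u(t,x)|\le\sum_{j\ge1}\ell_j^{-1}\norm{\Delta^2_{\ell_j}\Psi(t)}_\infty.
\]
In the $j$th term take $\tau=\min\{\epsilon2^{-js/2}\ell_j^{1-s},d(t)/2\}$, where $\epsilon>0$. Summing,
\[
\osc_\ell u(t)\le C\epsilon^{-1}\ell^s+2\ell/d(t)+C\epsilon\sup_{|t'-t|\le d(t)/2}\osc_\ell u(t').
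\]
For fixed $\ell$, the number $\Omega=\sup_t\osc_\ell u(t)/(\ell^s+\ell/d(t))$ is finite because $u$ is bounded. Since $d(t')\ge d(t)/2$ in the supremum above, $\Omega\le C/\epsilon+2+2C\epsilon\Omega$. Choose $\epsilon=1/(4C)$.
\end{proof}

The next proof combines Theorem~\ref{thm:regularity} with the arguments of \cite{cet,isett2,dh}. Together the two results give Theorem~\ref{thm:fkdv}(i).

\begin{proposition}\label{prop:energy}
A continuous periodic solution has constant energy in each of the following cases:
\begin{itemize}
\item[(a)] $s>1/3$;
\item[(b)] $u\in L^p_tC^\beta_x$ with $1\le p\le3$ and $\beta>\beta_p$;
\item[(c)] $s<1/3$ and $\dim\Sigma(u)<2s/(1-s)$.
\end{itemize}
\end{proposition}

\begin{proof}
We work on a compact time interval, so that $\osc_\ell u\lesssim\ell^s$ for $\ell\le1$. Let $u_\ell$ be the convolution of $u$ with an even mollifier supported in $[-\ell/2,\ell/2]$, and let $\En_\ell$ be its energy. By \eqref{eq:common},
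\[
\En_\ell'=\frac12\int_0^P\partial_xu_\ell\,\big((u^2)_\ell-u_\ell^2\big)\,dx,\qquad\text{so}\qquad|\En_\ell'|\lesssim\ell^{-1}(\osc_\ell u)^3.
\]
Also, $\En-\En_\ell$ is an average over $|z|\le\ell$ of half the energy of $u(\cdot+z)-u$. Hence $|\En-\En_\ell|\lesssim\ell^{2s}$.

In case (a), $|\En_\ell'|\lesssim\ell^{3s-1}\to0$. In case (b), $|\En'_\ell|\lesssim\ell^{s(3-p)+\beta p-1}\norm{u(t)}_{C^\beta}^p$, and the exponent is positive. In case (c), the choice $\ell=|t-t'|^{1/(1-s)}$ shows that $\En$ is H\"older continuous with exponent $2s/(1-s)$. Therefore $\En(\Sigma(u))$ is a null set. Outside $\Sigma(u)$ the energy is locally constant. Its range is thus an interval of measure zero.
\end{proof}

The only property of the kernel used so far, besides evenness and integrability, is the second estimate in \eqref{eq:kernel}. So Theorem~\ref{thm:regularity} and case (a) also hold for the Whitham equation, with $s=1/2$.

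\subsection{Modulated wave trains}

From now on $s<1/3$, and in this subsection we work with \eqref{eq:rescaled}. If $U$ is a solution, then $U+\psi_x$ is a solution exactly when
\begin{equation}\label{eq:potential}
\mathcal P(\psi):=\psi_t+U\psi_x+\tfrac12\psi_x^2+\D\psi
\end{equation}
depends only on $t$. The following proposition produces a prescribed change $\Phi$ in the potential. The price is $M$ much smaller jumps, at the finer length scale $h$.

\begin{proposition}\label{prop:train}
For every $N\in\N$ there is $j_0\in\N$ such that, for every $C_0$, there are $C,\eps_0>0$ with the following property. Let $\kappa\in(0,1]$, $0<\eps\le\eps_0$ and $0<h\le\eps^3$, and let $M\ge4$ be an integer. Let $U$ be a smooth solution of \eqref{eq:rescaled} on $[0,\eps]$ and $\Phi$ a smooth real function, with a common period in $2\pi h\N$. Assume that
\[
\norm{\partial_x^jU}_\infty\le C_0\quad(1\le j\le j_0),\qquad\norm{\partial_x^j\Phi}_\infty\le C_0\eps^6h^{2s}\quad(0\le j\le j_0).
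\]
Divide $[0,\eps]$ into $M$ equal steps. Then there is a real function $\psi$ of the same period, smooth on each closed step, such that
\begin{itemize}
\item[(i)] $\psi(0)=0$ and $\psi(\eps)=\Phi$;
\item[(ii)] $\norm{\partial_x^j\psi}_\infty\le Ch^{1+s-j}$ for $1\le j\le N$;
\item[(iii)] the jumps of $\psi$ between steps are at most $Ch^{1+s}/M$ in $L^\infty$;
\item[(iv)] on each step, $\mathcal P(\psi)$ differs from a constant by at most $C\eps^N$ in $L^\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
All constants below are independent of $\kappa,\eps,h,M$ and the period. We differentiate only a finite number of times, depending on $N$, and this fixes $j_0$.

\emph{Step 1: Lagrangian coordinates.} No bound on $U$ itself is assumed, so we follow its flow. Let $X_t=U(t,X)$ with $X(0,y)=y$, and put $J=X_y$ and $t=\eps r$. We regard all functions as functions of $(r,y)\in[0,1]\times\R$. The operator $\partial_t+U\partial_x$ becomes $\eps^{-1}\partial_r$, and $\partial_x=J^{-1}\partial_y$. For $f$ smooth on each step, define
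\[
\norm{f}_j=\sum_{i+l\le j}\Big(\sup|\partial_r^i\partial_y^lf|+M\sup\big|[\partial_r^i\partial_y^lf]\big|\Big).
\]
Derivatives are taken inside the steps, and $[\,\cdot\,]$ is the jump between consecutive steps. In these norms multiplication and $f\mapsto\int_0^rf$ are bounded, and composition with a smooth function is locally Lipschitz, uniformly in $M$.

With $W=U_x$ we have
\begin{equation}\label{eq:JW}
\partial_rJ=\eps WJ,\qquad\partial_rW=-\eps(W^2+\D W),
\end{equation}
and by \eqref{eq:D},
\[
\D f(y)=\int H(z\rho)\big(f(y-z)-f(y)\big)J(y-z)\,dz,\qquad\rho=\int_0^1J(y-\tau z)\,d\tau.
\]
The $y$-derivatives of $J$ and $W$ are bounded by the hypothesis on $U$, and $J=1+O(\eps)$. Differentiate the last formula at fixed $z$. Each derivative of $H(z\rho)$ is $O(|z|^{s-2})$, and $|z|^{s-2}\min(1,|z|)$ is integrable. Thus $\partial_r^i\partial_y^l\D f$ is controlled by the derivatives of $f$ and $J$ of order at most $i$ in $r$ and at most $l+1$ in $y$. Induction on $i$ in \eqref{eq:JW} now gives
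\begin{equation}\label{eq:lagr}
\norm{W}_j\le C,\qquad\norm{J-1}_j\le C\eps,\qquad\norm{\D f}_j\le C\norm{f}_{j+1}.
\end{equation}

\emph{Step 2: The ansatz.} On the step with index $l\in\{0,\dots,M-1\}$ set
\[
\chi=\min(l,M-1-l)/M.
\]
Then $\norm{\chi}_j\le2$ and $\int_0^1\chi^2\,dr\gtrsim1$, and $\chi$ vanishes on the first and last steps. Put $\sigma=\eps^5h^{2s}$, $n_0=2^{N+1}$, and
\begin{equation}\label{eq:ansatz}
\psi=\sigma g+\eps^2\chi h^{1+s}\sum_{n=1}^{n_0}\big(-ib_nE^n+\text{c.c.}\big),\qquad E=e^{i(y+\varphi)/h}.
\end{equation}
Here $g$, $\varphi$ and $b_1$ are real, and all unknowns are periodic in $y$. With $k=J^{-1}(1+\varphi_y)$,
\[
\psi_x=\sigma g_x+\eps^2\chi h^s\sum_{0<|n|\le n_0}a_nE^n,\qquad a_n=nkb_n-ih\partial_xb_n=\overline{a_{-n}}\quad(n\ge1).
\]
Let $Q_n=\sum_{i+l=n}a_ia_l$. The non-oscillating part of $\mathcal P(\psi)$ equals the constant $\eps^4h^{2s}\chi^2$ if
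\begin{equation}\label{eq:mean}
\partial_rg+\chi^2\big(\tfrac12Q_0-1\big)+\eps\big(\D g+\tfrac12\sigma g_x^2\big)=0.
\end{equation}
For a real function $c$ to be chosen, we impose
\begin{equation}\label{eq:phase}
\partial_r\varphi=-\eps(\sigma kg_x+h^sc).
\end{equation}
Put $\theta=h^{1-s}/\eps^2$, and note that $h\le\theta\le1$. By Lemma~\ref{lem:expansion} and \eqref{eq:phase}, the coefficient of $E^n$ in $\mathcal P(\psi)$, for $1\le n\le n_0$, is $\eps^2\chi h^{2s}$ times the left side of
\begin{equation}\label{eq:harmonic}
-i\eps\theta\,\partial_rb_n+\big(\omega(nk)-nc\big)b_n+\eps^2G_n=0,
\end{equation}
up to an error $O(h^N)$. Here
\[
G_n=\tfrac12\chi Q_n+\theta S_n,\qquad S_n=h^s\mathcal R_nb_n-i\sigma g_x\partial_xb_n.
\]

\emph{Step 3: The modulation system.} Write $b_1=1+v_1$, and $b_n=v_n+i\theta w_n$ for $n\ge2$. The real unknowns are
\[
Z=\big(g,\ \varphi,\ v_1,\ (v_n,w_n)_{2\le n\le n_0}\big).
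\]
Since $h\le\theta$, each $\im a_n$ is $\theta$ times a polynomial in $Z$ and its derivatives with bounded coefficients. The same is then true of $\im Q_n$. Hence $\re G_n$ and $\theta^{-1}\im G_n$ are uniformly smooth functions of $\chi$, $J$, $Z$ and finitely many $y$-derivatives.

We let the real part of \eqref{eq:harmonic} for $n=1$ define
\[
c=\omega(k)+\eps^2b_1^{-1}\re G_1.
\]
For $n\ge2$ and $k\in[1/2,2]$ we have $n\omega(k)-\omega(nk)\gtrsim1$, because $\omega(\xi)/\xi$ is strictly decreasing, uniformly for $\kappa h\in[0,1]$. So $D_n=nc-\omega(nk)$ is bounded below when $Z$ and $\eps$ are small. The remaining parts of \eqref{eq:harmonic} read
\begin{equation}\label{eq:slaved}
\begin{aligned}
\partial_rv_1&=\eps\,\theta^{-1}\im G_1,\\
v_n&=\eps D_n^{-1}\big(\theta^2\partial_rw_n+\eps\re G_n\big),\\
w_n&=\eps D_n^{-1}\big(-\partial_rv_n+\eps\,\theta^{-1}\im G_n\big).
\end{aligned}
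\end{equation}
Moreover,
\[
\tfrac12Q_0=J^{-2}(1+\varphi_y)^2(1+v_1)^2+h^2(\partial_xv_1)^2+\sum_{n\ge2}|a_n|^2.
\]
Thus every term of $\frac12Q_0-1-2(v_1+\varphi_y)$ is at least quadratic in $Z$ or contains a factor $J^{-1}-1$.

Consequently \eqref{eq:mean}, \eqref{eq:phase} and \eqref{eq:slaved} form a system $\mathcal LZ=f(Z)$, where
\[
\mathcal LZ=\big(\partial_rg+2\chi^2(v_1+\varphi_y),\ \partial_r\varphi,\ \partial_rv_1,\ (v_n,w_n)_{n\ge2}\big).
\]
By \eqref{eq:lagr} there is $d=d(N)$ such that, whenever $\norm{Z}_{j+d}$ and $\norm{Z'}_{j+d}$ are $O(\eps)$,
\begin{equation}\label{eq:contraction}
\norm{f(Z)}_j\le C\eps,\qquad\norm{f(Z)-f(Z')}_j\le C\eps\norm{Z-Z'}_{j+d}.
\end{equation}
We require $g,\varphi,v_1$ to be continuous in $r$, and we impose
\begin{equation}\label{eq:side}
g|_{r=0}=\varphi|_{r=0}=0,\qquad g|_{r=1}=F:=\sigma^{-1}\Phi(X(\eps,\cdot)).
\end{equation}
The hypothesis on $\Phi$ gives $\norm{F}_j\le C\eps$.

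\emph{Step 4: Iteration.} For a given right side $f$, the linear problem $\mathcal LZ=f$ with these conditions has a unique solution. Indeed, $\varphi$, $v_1$ and $g$ are found by integration in $r$. The free initial value $v_1(0,y)$ contributes $-2v_1(0,y)\int_0^1\chi^2\,dr$ to $g(1,y)$, so it is fixed by the last condition in \eqref{eq:side}. This gives
\[
\norm{Z}_j\le C(\norm{f}_{j+1}+\norm{F}_j).
\]
Put $Z^0=0$, and let $Z^{i+1}$ solve $\mathcal LZ^{i+1}=f(Z^i)$ with \eqref{eq:side}. Each iteration costs $d+1$ derivatives, and we perform only $N$ of them. By \eqref{eq:contraction} and induction, $\norm{Z^i}_j\le C\eps$ and $\norm{Z^i-Z^{i-1}}_j\le C\eps^i$. Hence
\[
\mathcal LZ^N-f(Z^N)=f(Z^{N-1})-f(Z^N)=O(\eps^{N+1}).
\]
In $Z^i$ the harmonics $b_n$ vanish for $n>2^i$, again by induction. For $Z^N$ we therefore have $Q_n=0$ when $n>n_0$, so no harmonic of $\mathcal P(\psi)$ has been left out.

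Define $\psi$ by \eqref{eq:ansatz} with $Z=Z^N$. The errors in \eqref{eq:mean}, \eqref{eq:phase} and \eqref{eq:slaved} enter $\mathcal P(\psi)$ with bounded factors. (For \eqref{eq:phase} the factor is $O(\eps h^s)$.) This proves (iv). Property (i) follows from \eqref{eq:side}, and (ii) from differentiating \eqref{eq:ansatz}. Finally, $g$ and $\varphi$ are continuous in $r$, while $[\chi b_n]=O(1/M)$ by the definition of the norms. This proves (iii).
\end{proof}

\subsection{Construction of the solutions}

We return to \eqref{eq:fkdv} with period $P$. Fix parameters
\[
0<\eta\le\min\Big\{\frac1{100},\frac s2,\frac{1-3s}{12}\Big\},\qquad N=\lceil32/\eta^2\rceil,\qquad m\ge\max\{N,\ j_0/\eta\},
\]
where $j_0=j_0(N)$ is from Proposition~\ref{prop:train} and $m$ is an integer. A smooth periodic function $v$ \emph{has scale} $\lambda$ if
\[
\norm{v_x}_\infty\le\lambda^{1-s}\qquad\text{and}\qquad\norm{\partial_x^mv}_{L^2}\le\lambda^{m-1}.
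\]
It then also has every larger scale. After the rescaling \eqref{eq:scaling}, both norms are at most one. Interpolation on unit intervals therefore gives, for large $\lambda$,
\begin{equation}\label{eq:interp}
\norm{\partial_x^jv}_\infty\le C_m\lambda^{j-s}\qquad(1\le j\le m-1).
\end{equation}

A \emph{chain} is a function $u$ made of finitely many smooth solutions on consecutive time intervals, all with the same mean. At a \emph{junction} $t_*$ between two pieces, $u(t_*+)-u(t_*-)=\Phi_x$ for some periodic $\Phi$. The junction is \emph{admissible at scale} $\lambda$ if the following conditions hold:
\begin{itemize}
\item the \emph{window} $[t_*-\lambda^{s-1},t_*]$ lies in the piece to the left;
\item this piece has scale $\lambda$ throughout the window, and $u(t_*+)$ has scale $\lambda$;
\item $\Phi$ can be chosen with $\norm{\Phi}_\infty\le\delta(\lambda):=\lambda^{-1-s-2s\eta-7\eta^2}$.
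\end{itemize}
For such a junction, let $\mathcal N_j$ be $\lambda^{1-j}$ times the supremum of $\norm{\partial_x^ju}_{L^2}$ over the window and $t_*+$. Thus $\mathcal N_m\le1$.

\begin{lemma}\label{lem:refine}
There is $\lambda_0=\lambda_0(\eta,m)$ with the following property. A junction that is admissible at a scale $\lambda\ge\lambda_0$ can be replaced by finitely many new ones, by changing the chain only inside its window, in such a way that:
\begin{itemize}
\item[(i)] the new junctions are admissible at scales $\lambda'\ge2\lambda$, their windows lie in the old window, and $\sum(\lambda')^{-\alpha}\le\frac12\lambda^{-\alpha}$ for every $\alpha\ge2s+12\eta$;
\item[(ii)] the change $v$ in the chain satisfies $\norm{v}_\infty\le\lambda^{-s}$ and $\norm{v_x}_\infty\le\lambda^{1-s+\eta}$;
\item[(iii)] for every $j\ge m$, the new junctions satisfy $\mathcal N_j'\le C_j\lambda^{-1}(\mathcal N_j+1)$, where $C_j$ depends only on $j,\eta,m,s,P$.
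\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ be the piece to the left of the junction. Throughout, $\lambda$ is taken large. Set
\[
\eps=\lambda^{-\eta^2},\qquad M=\lceil\lambda^{2s\eta+11\eta^2}\rceil,\qquad\nu=\lambda^{1+\eta+\eta^2},\qquad\lambda_1=\lambda^{1+\eta+2\eta^2},
\]
and choose $h\in[\frac12\lambda^{-\eta},\lambda^{-\eta}]$ with $P\lambda\in2\pi h\N$.

\emph{Step 1: The wave train.} Rescale by \eqref{eq:scaling}, under which $\Phi$ is multiplied by $\lambda^{1+s}$. By \eqref{eq:interp}, the derivatives of $\tilde U$ of orders $1,\dots,m-1$ are bounded, and so is $\partial_x^m\tilde\Phi$. Also $\norm{\tilde\Phi}_\infty\le\lambda^{-2s\eta-7\eta^2}$. Since $j_0/m\le\eta$ and $2s+7\eta\le1$, the Landau--Kolmogorov inequality gives
\[
\norm{\partial_x^j\tilde\Phi}_\infty\le C\lambda^{-(2s\eta+7\eta^2)(1-j/m)}\le C\eps^6h^{2s}\qquad(0\le j\le j_0).
\]
Apply Proposition~\ref{prop:train} and scale back. We obtain a function $\psi$ on $[t_*-\eps\lambda^{s-1},t_*]$ which starts at $0$, ends at $\Phi$, and satisfies
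\begin{equation}\label{eq:psi}
\norm{\partial_x^j\psi}_\infty\le C\lambda^{(1+\eta)(j-1-s)}\quad(1\le j\le N),\qquad\norm{[\psi]}_\infty\le CM^{-1}\lambda^{-(1+\eta)(1+s)}.
\end{equation}
On each step, $\bar u=U+\psi_x$ solves \eqref{eq:fkdv} with a right side $R_x$, where $\norm{R}_\infty\le C\lambda^{-32}$. Furthermore $\norm{\bar u_x}_\infty\le\frac12\lambda_1^{1-s}$.

\emph{Step 2: Exact solutions.} Each step has length at least $\frac12\lambda^{s-1-2s\eta-12\eta^2}$. This exceeds $\lambda_1^{s-1}$ because $12\eta\le1-3s$. (This is where $s<1/3$ is essential.) Divide each step into equal subintervals of length between $\lambda_1^{s-1}$ and $2\lambda_1^{s-1}$. There are at most $\lambda^{2\eta}$ subintervals in all.

Let $\Pi$ be the projection onto the frequencies $|\xi|\le\nu$. On each subinterval, let $u$ be the smooth solution that equals $U+\Pi\psi_x$ at the left endpoint. Write $u=\bar u+\zeta_x$, with $\zeta$ of mean zero. At the left endpoint, \eqref{eq:psi} gives
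\[
\norm{\zeta}_{L^2}=\norm{(1-\Pi)\psi}_{L^2}\le\nu^{-N}\norm{\partial_x^N\psi}_{L^2}\le C\lambda^{-32}.
\]
The following estimates hold at that endpoint, and afterwards as long as $\norm{u_x}_\infty\le\lambda_1^{1-s}$. During this time $\int\norm{u_x}_\infty\,dt\le2$. By \eqref{eq:sobolev}, for $j\ge m$,
\begin{equation}\label{eq:high}
\norm{\partial_x^ju}_{L^2}\le C_j\big(\mathcal N_j\lambda^{j-1}+\nu^j\big)\le C_j\lambda^{-1}(\mathcal N_j+1)\lambda_1^{j-1},
\end{equation}
where we used $j\eta^2\ge3$. In particular $\norm{\partial_x^mu}_{L^2}\le\lambda_1^{m-1}$. Up to a function of $t$ alone,
\begin{equation}\label{eq:zeta}
B\zeta_t+\tfrac12(u+\bar u)\zeta_x+S\zeta=-BR,
\end{equation}
in the notation of \eqref{eq:common}. Pairing with $\zeta$ and using Gr\"onwall's inequality gives $\norm{\zeta}_{L^2}\le C\lambda^{-32}$. From \eqref{eq:high}, \eqref{eq:interp} and \eqref{eq:psi} we also have $\norm{\zeta}_{H^4}\le C\lambda_1^3\le C\lambda^4$. Hence
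\begin{equation}\label{eq:zetasmall}
\norm{\zeta}_{C^2}\le C\norm{\zeta}_{L^2}^{1/4}\norm{\zeta}_{H^4}^{3/4}\le C\lambda^{-5}.
\end{equation}
It follows that $\norm{u_x}_\infty\le\frac34\lambda_1^{1-s}$. By continuity, $u$ exists on the whole subinterval and has scale $\lambda_1$ there.

We replace $U$ by these solutions. The first of them is simply a continuation of $U$, because $\psi$ starts at zero. Property (ii) follows from \eqref{eq:psi} and \eqref{eq:zetasmall}, and (iii) from \eqref{eq:high}.

\emph{Step 3: The new junctions.} Between two subintervals, the jump of the potential is $[\psi]+[\zeta]$. At $t_*$ it is $-\zeta(t_*-)$, because $\psi$ ends at $\Phi$. Multiplying out the exponent, we find
\[
\delta(\lambda_1)\ge\lambda^{-(1+\eta)(1+s)-2s\eta-\frac{21}2\eta^2}.
\]
By \eqref{eq:psi} and \eqref{eq:zetasmall}, the $M-1$ junctions between steps are therefore admissible at scale $\lambda_1$. At all other junctions the jump is at most $C\lambda^{-5}\le\delta(\lambda^2)$, so they are admissible at scale $\lambda^2$. Finally, for $\alpha\ge2s+12\eta$,
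\[
M\lambda_1^{-\alpha}+\lambda^{2\eta}\lambda^{-2\alpha}\le\big(2\lambda^{-\eta^2}+\lambda^{-2s}\big)\lambda^{-\alpha}\le\tfrac12\lambda^{-\alpha}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fkdv}\textup{(ii)}]
Choose parameters $(\eta_i,m_i)$ as above, with $\eta_i$ decreasing to $0$ and $m_i$ increasing, and put $m=m_1$. Let $u_0$ be the chain formed by $U$ and $V$. Fix $\lambda\ge\lambda_0(\eta_1,m_1)$ so large that $\lambda^{s-1}<T/2$ and $U$ has scale $\lambda/2$ at all times. If the number $\delta$ in the theorem is small enough, the junction at $t=0$ is admissible at scale $\lambda$.

Given $u_q$, we obtain $u_{q+1}$ by applying Lemma~\ref{lem:refine} to every junction. The windows lie in different pieces, so these changes do not interfere. The smallest scale at least doubles each time. We start with the parameters $(\eta_1,m_1)$, and pass from $(\eta_i,m_i)$ to $(\eta_{i+1},m_{i+1})$ as follows. By Lemma~\ref{lem:refine}(iii), after finitely many generations all junctions have $\mathcal N_{m_{i+1}}\le1$ and scale at least $\lambda_0(\eta_{i+1},m_{i+1})$. Since $\delta(\lambda)$ increases when $\eta$ decreases, they are then admissible for the new parameters, at the same scales.

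Let $\mathcal W_q(\alpha)$ be the sum of $\lambda^{-\alpha}$ over the junctions of $u_q$. As $\eta\to0$, Lemma~\ref{lem:refine}(i) shows that
\begin{equation}\label{eq:weights}
\mathcal W_q(\alpha)\le C_\alpha2^{-q}\qquad\text{for every }\alpha>2s.
\end{equation}

\emph{The limit is a continuous solution.} By Lemma~\ref{lem:refine}(ii), $u_q$ converges uniformly to a function $u$. At a junction of scale $\lambda$,
\[
\norm{\Phi_x}_\infty\lesssim\norm{\Phi}_\infty^{1/2}\norm{\Phi_{xx}}_\infty^{1/2}\lesssim\lambda^{-s}.
\]
So the jumps of $u_q$ tend to zero uniformly, and $u$ is continuous. In distributions, $u_q$ solves \eqref{eq:fkdv} with a right side consisting of the terms $\Phi_x$ times Dirac masses at the junctions. Since $\sum\norm{\Phi}_\infty\le\mathcal W_q(1)\to0$, the limit $u$ is a solution. It equals $U$ for $t\le-T/2$ and $V$ for $t\ge0$. By Theorem~\ref{thm:regularity}, it lies in $L^\infty_tC^s_x$.

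\emph{Time integrability.} On a window of scale $\lambda$, Lemma~\ref{lem:refine}(ii) gives $\norm{u_{q+1}-u_q}_{C^\beta}\lesssim\lambda^{\beta-s+\eta}$. The window has length $\lambda^{s-1}$, so
\[
\norm{u_{q+1}-u_q}_{L^p_tC^\beta_x}^p\lesssim\mathcal W_q\big(1-s-p(\beta-s+\eta)\big).
\]
If $\beta<\beta_p$, then $1-s-p(\beta-s)>2s$. For large $q$ the argument of $\mathcal W_q$ thus exceeds a fixed $\alpha>2s$. By \eqref{eq:weights} the differences are summable, and $u\in L^p_tC^\beta_x$.

\emph{Singular times.} Outside the windows of $u_q$ we have $u=u_q$, which is smooth there. These windows therefore cover $\Sigma(u)$. The sum of their lengths raised to the power $\alpha/(1-s)$ is $\mathcal W_q(\alpha)$, which tends to zero for every $\alpha>2s$. Hence $\dim\Sigma(u)\le2s/(1-s)$. If the energies of $U$ and $V$ differ, equality follows from Proposition~\ref{prop:energy}(c).
\end{proof}

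\section{The fDP equation}\label{sec:fdp}

\subsection{Regularity and conservation of energy}

Repeat the proof of Theorem~\ref{thm:regularity} with $Y=\frac32\Lambda^{-s}u^2$. The estimate \eqref{eq:Y} acquires the factor $3\norm{u}_\infty$. So the theorem holds with a constant that also depends on $\norm{u}_\infty$. Proposition~\ref{prop:energy} uses only this bound and \eqref{eq:common}. This proves part (i) of Theorem~\ref{thm:fdp}.

\subsection{Construction of the solutions}

The rescaling \eqref{eq:scaling} turns \eqref{eq:fdp} into
\begin{equation}\label{eq:rescaledfdp}
\tilde u_t+\tilde u\tilde u_x+\tfrac32\partial_x\Lambda_\kappa\tilde u^2=0.
\end{equation}
For a solution $U$ of this equation, put $A=3\kappa^sU$ and $W=U_x$. The expression \eqref{eq:potential} is replaced by
\[
\mathcal P(\psi)=\psi_t+U\psi_x+\tfrac12\psi_x^2+\D(A\psi)+3\Lambda_\kappa\big(\tfrac12\psi_x^2-W\psi\big).
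\]

\begin{proposition}\label{prop:trainfdp}
Proposition~\ref{prop:train} holds for \eqref{eq:rescaledfdp} and this $\mathcal P$, under the additional assumptions $C_0^{-1}\le A\le C_0$ and $\kappa^s\le h$.
\end{proposition}

\begin{proof}
We use the same ansatz, and go through the four steps.

In Step 1, the equation for $W$ in \eqref{eq:JW} is replaced by
\[
\partial_rW=-\eps\big(W^2+\D(AW)\big),\qquad\partial_rA=-3\eps\Lambda_\kappa(AW),\qquad A_x=3\kappa^sW.
\]
In Lagrangian coordinates,
\[
\Lambda_\kappa f(y)=\int\kappa K_s(\kappa z\rho)f(y-z)J(y-z)\,dz.
\]
By \eqref{eq:kernel}, the $(r,y)$-derivatives of this kernel are integrable in $z$, uniformly in $\kappa$. The same induction as before gives \eqref{eq:lagr} and $\norm{A}_j\le C$. It also shows that $\Lambda_\kappa$ is bounded in the norms $\norm{\cdot}_j$. Let $\Lambda_\kappa^0$ be convolution with $\kappa K_s(\kappa\,\cdot)$ in the variable $y$. Since $\norm{J-1}_j\le C\eps$, the operator $\Lambda_\kappa-\Lambda^0_\kappa$ has norm $O(\eps)$.

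In Step 2, $\omega(nk)$ is replaced by $A\omega(nk)$ and $\mathcal R_nb_n$ by $\mathcal R_n(Ab_n)$. By Lemma~\ref{lem:expansion}, the terms containing $\Lambda_\kappa$ add to \eqref{eq:harmonic} the factor $\kappa^s$ times a uniformly smooth differential expression. This expression is linear in $b_n$ and $Q_n$. As $\kappa^s\le h\le\eps^2\theta$, it can be included in $S_n$. The non-oscillating part of $\mathcal P(\psi)$ equals $4\eps^4h^{2s}\chi^2$ if, in place of \eqref{eq:mean},
\[
\partial_rg+(1+3\Lambda_\kappa)\Big(\chi^2\big(\tfrac12Q_0-1\big)+\tfrac12\eps\sigma g_x^2\Big)+\eps\big(\D(Ag)-3\Lambda_\kappa(Wg)\big)=0.
\]

In Step 3, $D_n=nc-A\omega(nk)$ is still bounded below, because $A\ge C_0^{-1}$. The first component of $\mathcal LZ$ becomes
\[
\partial_rg+2\chi^2(1+3\Lambda_\kappa^0)(v_1+\varphi_y).
\]
The term with $\Lambda_\kappa-\Lambda_\kappa^0$ is moved into $f$, and \eqref{eq:contraction} remains true.

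In Step 4, finding $v_1(0,\cdot)$ now requires inverting $1+3\Lambda_\kappa^0$. By \cite[Section 2.2]{orke}, $(1+3\Lambda^{-s})^{-1}$ is the identity minus a convolution with an integrable kernel. After dilation, $(1+3\Lambda^0_\kappa)^{-1}$ is therefore bounded in the norms $\norm{\cdot}_j$, uniformly in $\kappa$. The rest of the proof is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fdp}\textup{(ii)}]
In the original variables $A=3U$. The condition $\kappa^s\le h$ holds in Lemma~\ref{lem:refine} because $\eta\le s/2$. The estimates \eqref{eq:sobolev} and \eqref{eq:zeta} were stated for both equations. So Lemma~\ref{lem:refine} holds for the fDP equation whenever the chain lies between two fixed positive constants on the window, with $\lambda_0$ and $C_j$ depending on these constants.

By Lemma~\ref{lem:refine}(ii), the total change during the iteration is at most $\sum_q(2^q\lambda)^{-s}$, where $\lambda$ is the initial scale. Take $\lambda$ so large that this is less than $\frac12\min U$. Then all chains lie between $\frac12\min U$ and $2\max U$ for $t<0$, and the proof of Theorem~\ref{thm:fkdv}(ii) applies as written.
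\end{proof}

\end{document}
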